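\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\calclayout

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\PB}{{\mathcal P}}
\newcommand{\KM}{\mathrm K^{\mathrm M}}
\newcommand{\ot}{\otimes}
\newcommand{\lot}{\otimes^{\mathbb L}}
\newcommand{\rarrow}{\longrightarrow}
\newcommand{\st}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Br}{Bar}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\chr}{char}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
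\newtheorem*{cor}{Corollary}

\newcommand{\Section}[1]{\bigskip\section{#1}\medskip}
\numberwithin{equation}{section}

\begin{document}

\title[Third homology of the Milnor ring]
{The Third Homology of the Milnor Ring \\
and Artin--Tate Motives with Finite Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 Let $l$ be a prime and $K$ a field which contains a primitive
$l$-th root of unity or has characteristic~$l$.
 We prove that the space $\Tor_3$ of the algebra $\KM(K)/l$ is
concentrated in internal degree~$3$, as the Koszulity conjecture
predicts.
 This makes Positselski's description of Tate motives with finite
coefficients by complexes of filtered Galois modules unconditional
in any five consecutive weights.
 We also show that the silly filtration conjecture for Artin--Tate
motives with coefficients $\Z/m$ depends only on the prime divisors
of~$m$.
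 Hence Positselski's Koszulity criterion needs only roots of unity
of prime orders.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}
\medskip

\setcounter{subsection}{-1}
\subsection{{}}
 Let $M/K$ be a Galois extension of fields and $k=\Z/m$.
 The motives $k[L](i)$, where $K\subset L\subset M$ and $L/K$ is
finite, generate a triangulated category~$\D$.
 Their iterated extensions form an exact subcategory $\M\subset\D$,
and there are comparison maps
$$
 \theta^c\colon\Ext^c_\M(X,Y)\rarrow\Hom_\D(X,Y[c]),
 \qquad X,\,Y\in\M.
$$
 Positselski's \emph{silly filtration conjecture}~\cite[9.2]{P1}
asserts that all of them are bijective.
 For $m$ prime to $\chr K$, he identified $\M$ with an explicit
category $\F$ of filtered Galois modules, so the conjecture says
that $\D\simeq\D^b(\F)$.

 The main theorem of~\cite{P1} (see 9.1 and~9.5 there) is
a criterion.
 When $K$ contains a primitive $m$-th root of unity, the conjecture
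is equivalent to Koszulity of the ring of diagonal motivic cohomology.
 For $M=K$ this ring is $\KM(K)/m$.

\subsection{{}}
 A graded algebra $A$ over a field $k$ is Koszul if the spaces
$H_{i,n}(A)=\Tor^A_{i,n}(k,k)$ vanish for $n>i$.
 The Milnor ring is quadratic by construction, which gives
the vanishing for $i\le2$.
 Its Koszulity modulo a prime~$l$, a conjecture going back to
Positselski and Vishik~\cite{PV}, has been verified for special classes
of fields.
 These include local and global fields~\cite{P2} and fields whose
maximal pro-$l$ Galois groups are of elementary type~\cite{MPQT}.
 For general fields, as far as we know, even the vanishing of
$H_{3,4}$ has been open.

\subsection{{}}
 We settle the case $i=3$.

\begin{thm1}
 Let $K$ be a field which contains a primitive $l$-th root of unity
or has characteristic~$l$.
 Then $H_{3,n}(\KM(K)/l)=0$ for all $n>3$.
\end{thm1}

 For $l=2$ this applies to every field.
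 We deduce that the ideal of Steinberg relations in the exterior
algebra has only linear first syzygies, and that the graded group
algebra of the maximal pro-$l$ Galois group agrees with the quadratic
dual of $\KM(K)/l$ through degree~$5$.
 The precise statements are in \ref{steinberg-ideal}
and~\ref{group-coalgebra}.

\subsection{{}}
 Let us assign the weight~$i$ to $k[L](i)$.
 Denote by $\M_{\ge a}$ and $\M_{\le b}$ the subcategories of iterated
extensions of such objects of weights $\ge a$ and~$\le b$.

\begin{thm2}
 Let $M/K$ be a Galois extension and $m\ge2$.
\begin{enumerate}
\item The silly filtration conjecture holds for $M/K$ with coefficients
$\Z/m$ if and only if it holds with coefficients $\Z/l$ for all primes
$l\mid m$.
 If $K$ contains a primitive $l$-th root of unity for every prime
$l\mid m$ other than\/ $\chr K$, then it is equivalent to Koszulity of
the big graded rings of diagonal cohomology with coefficients $\Z/l$,
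\ $l\mid m$.
\item Suppose that $[M:K]$ is finite and prime to~$m$, and that $M$
contains a primitive $l$-th root of unity for every prime $l\mid m$
other than\/ $\chr K$.
 Let $X\in\M_{\ge a}$ and $Y\in\M_{\le b}$.
 Then $\theta^c$ is bijective for $c\ge b-a-1$ and surjective for
$c=b-a-2$.
 If $b-a\le4$, it is bijective for all~$c$.
\end{enumerate}
\end{thm2}

 Part~(1) weakens the hypothesis of Positselski's criterion.
 For instance, no condition on $K$ remains when $m=2^r$.
 Such a reduction to prime coefficients is the goal set out in
the introduction to~\cite{P3}.
 Part~(2) involves no Koszulity hypothesis.
 The norm residue theorem and quadraticity of the Milnor ring would
only give its last assertion for $b-a\le3$.

\subsection{{}}
 The proof of Theorem~1 compares a field $F$ with $F(t)$.
 The norm residue theorem implies that every class in $H_{3,n}$ over
$F$ is the difference of two specializations of a class over $F(t)$.
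 So it is enough to show that, for $n>3$, all classes over $F(t)$ are
constant.
 We invert the irreducible polynomials $P$ one at a time.
 No new classes appear at the step~$P$ provided that all elements of
$H_{3,3}$ over the residue field can be lifted using polynomials of
degree smaller than $\deg P$.
 This is possible for elements coming from complements of hyperplanes
over the prime field.
 The heart of the paper is the proof that all elements of $H_{3,3}$
are of this kind.
 It uses the same comparison of $F$ with $F(t)$ once more.

\subsection{{}}
 The filtration by degree is due to Milnor and Tate~\cite{Mil,BT}.
 The closest earlier work is that of Rudenko~\cite{Ru}.
 He combined this filtration with Suslin's theorem on the Bloch group
to prove homotopy invariance of the cohomology of Goncharov's complexes
in the degree next to the top one.
 Sections~\ref{filtration-secn} and~\ref{weight-three-secn} adapt
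his strategy to tensors modulo~$l$.
 Bolbachan~\cite{Bol} identified that cohomology with motivic
cohomology in characteristic zero; see also~\cite{KRS} for weight
three.
 The case $c=b-a-1$ of Theorem~2(2) is analogous to his theorem.
 The third Harrison homology of the Milnor ring occurs in the work of
Galatius, Kupers, and Randal-Williams~\cite{GKR} on general linear
groups.
 The results just listed have rational coefficients.

 We learned the method of semilocal simplices from Suslin and
Voevodsky~\cite{SV,S2}; Garkusha~\cite{Gar} has applied it to Milnor
K-theory.
 Proposition~\ref{criterion} extends \cite[Theorem~C.1]{P1}, which
treats Tate objects over coefficient rings of finite homological
dimension.

\subsection{{}}
 We do not prove the full Koszulity conjecture.
 The first space left open is~$H_{4,5}$.

 Section~\ref{homological-secn} contains two homological lemmas.
 Section~\ref{semilocal-secn} states the results of K-theory that we
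quote and draws consequences from them.
 The computations over $F(t)$ occupy Sections~\ref{filtration-secn}
and~\ref{weight-three-secn}.
 Section~\ref{silly-secn} deals with categories of motives.
 Both theorems are proved in Section~\ref{conclusions-secn}.

\Section{Diagonal Complexes}  \label{homological-secn}

\subsection{Notation}
 In Sections~\ref{homological-secn}--\ref{weight-three-secn} we put
$k=\Z/l$.
 Our algebras $A=k\oplus A_1\oplus A_2\oplus\dotsb$ are graded
commutative, and the internal degree is called the \emph{weight}.
 The reduced bar-complex $\Br(A)$ computes $H(A)=\Tor^A(k,k)$.
 With $V=A_1$ and $R=\Ker(V\ot V\to A_2)$, its diagonal homology is
$$
 C_n(A)=H_{n,n}(A)=\bigcap\nolimits_{j=1}^{n-1}
 V^{\ot j-1}\ot R\ot V^{\ot n-j-1}\subset V^{\ot n}.
$$
 Elements of this space will be called \emph{integrable tensors}.

 Let $N$ be a complex of vector spaces with nonnegative homological
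degrees~$i$ and weights~$n$.
 We call it \emph{$s$-diagonal} if $H_{i,n}(N)=0$ whenever $i\le s$
and $i<n$.
 The condition can also be imposed in weights $\le w$ only.
 It is preserved by tensor products.
 An algebra is $s$-diagonal if its bar-complex is.
 Thus the $2$-diagonal algebras are the quadratic ones.

\subsection{Change of rings}  \label{large}
 The next lemma is a truncated form of Levin's theorem on large
homomorphisms~\cite{Lev}.

\begin{lem}
 Let $A\rarrow\bar A$ be a morphism of algebras.
 Suppose that, in weights $\le w$, the algebra $A$ is $s$-diagonal,
$\bar A$ is $(s+1)$-diagonal, and the maps $C_j(A)\rarrow C_j(\bar A)$
are surjective for $j\le s+1$.
 Then $N=\bar A\lot_Ak$ is $s$-diagonal in weights $\le w$.
\end{lem}

\begin{proof}
 Represent $N$ by the two-sided bar-complex $\Br(\bar A,A,k)$.
 The shuffle product makes it a commutative DG-algebra over~$\bar A$.
 The commutative DG-algebra $\Br(k,\bar A,N)$ computes $H(A)$.
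 Filtering it by the weight of the factor $N$, we get a multiplicative
spectral sequence, finite in each weight,
\begin{equation}  \label{spectral}
 H(\bar A)\ot H(N)\Longrightarrow H(A).
\end{equation}
 Its differentials increase the weight of the second factor, and its
edge map is the natural map $H(A)\rarrow H(\bar A)$.
 Hence they vanish on $1\ot H(N)$ and on $C_j(\bar A)\ot1$ for
$j\le\min(s+1,w)$, and therefore on products of such elements.

 Suppose that $H_{i,n}(N)\ne0$ with $i\le s$ and $i<n\le w$, and take
the smallest such~$n$.
 Since $H_{i,n}(A)=0$, this space must be hit by differentials from
the terms $H_{p,a}(\bar A)\ot H_{q,b}(N)$ with $p+q=i+1$, \ $a+b=n$,
and $a\ge1$.
 Such a term is zero unless $p\ge a$ and $q\ge b$.
 As $i+1\le n$, this forces $p=a\le s+1$.
 The differentials vanish on these terms, a contradiction.
\end{proof}

\subsection{Adjoining a residue}  \label{gysin}
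\begin{lem}
 Let $A\subset A'$ be a subalgebra and $A\rarrow\bar A$ a morphism.
 Suppose that the right $A$-module $A'/A$ is isomorphic to $\bar A$
with the weights raised by one.
 If $A$ and $N=\bar A\lot_Ak$ are $s$-diagonal in weights $<n$, then
$H_{i,n}(A)\rarrow H_{i,n}(A')$ is surjective for $i\le s+1$, \ $i<n$.
\end{lem}

\begin{proof}
 Put $E=A'/A$, and filter $\Br(A')$ by the number of tensor factors
not lying in~$A$.
 The lowest term of the filtration is $\Br(A)$.
 The $r$-th quotient is the iterated bar-complex computing
$k\lot_AE\lot_A\dotsb\lot_AE\lot_Ak$, with $r$ factors $E$ and with
the homological degrees raised by~$r$.

 For any complex $X$ of graded left $A$-modules, the filtration by
the weight of $X$ on $E\lot_AX$ has the associated graded complex
$(E\lot_Ak)\ot X$.
 The same holds with $k$ in place of~$E$.
 Applying this repeatedly, we bound the homology of the $r$-th quotient
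by that of $\Br(A)\ot N^{\ot r}$ with both gradings raised by~$r$.
 For $r\ge1$ the latter vanishes in the bidegrees in question.
\end{proof}

\Section{Semilocal Simplices}  \label{semilocal-secn}

\subsection{Milnor algebras of regular rings}  \label{facts}
 For a regular domain $O$, let $A(O)$ be the subalgebra of
$\KM(\Frac O)/l$ generated by $V(O)=O^*/O^{*l}$.
 We write $R(O)$ and $C_n(O)$ for the related spaces, so that
\begin{equation}  \label{intersection}
 C_n(O)=C_n(\Frac O)\cap V(O)^{\ot n}.
\end{equation}
 A uniformizer $\pi$ of a discrete valuation defines a specialization
homomorphism to the Milnor ring of the residue field, which takes
$\{\pi^ju\}$ to $\{\bar u\}$ for a unit~$u$ \cite[\S2]{Mil}.
 Specializing along a regular system of parameters shows that $A(O)$
is functorial for all homomorphisms of regular domains.

 Call a field $F$ \emph{admissible} if it is infinite and either
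contains a primitive $l$-th root of unity~$\zeta$ or has
characteristic~$l$.
 In the latter case set $\zeta=1$.
 Let $F\st p$ be the semilocal ring of the vertices of the algebraic
simplex~$\Delta^p_F$.
 These rings form a simplicial ring with $F\st0=F$.
 The ring $F\st1$ consists of the functions in $F(t)$ regular at
$0$ and~$1$.
 We use the following known results, where $O=F\st p$.

\begin{enumerate}
\renewcommand{\theenumi}{\Alph{enumi}}
\item The ring $\KM(O)$, generated by $O^*$ with the relations
$x\ot(1-x)$, is isomorphic to $\bigoplus_nH^n(O,\Z(n))$, and
$\KM(O)/l$ embeds into $\KM(\Frac O)/l$ \cite{EM,Ke}.
 So $A(O)$ is quadratic and $A_n(O)=H^n(O,\Z/l(n))$.
\item If $l\ne\chr F$, then $H^i(O,\Z/l(n))$ is the \'etale cohomology
group $H^i(O,\mu_l^{\ot n})$ for $i\le n$ and is zero for $i>n$
\cite{Voe,SV,GL2}.
 If $l=\chr F$, it is zero for $i\ne n$ \cite{GL1}.
\item For $n\ge1$, the total complex of the simplicial complex
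$R\Gamma(F\st\bullet,\Z(n))$ is acyclic.
 This is the rational contractibility of the motivic complexes;
see \cite[\S9]{SV} and~\cite[\S2]{S2}.
\end{enumerate}

\subsection{Contracting the third homology}  \label{contraction}
\begin{lem}
 Let $F$ be admissible.
 Then $H_0(A_1(F\st\bullet))=0$, and the simplicial vector space
$A_n(F\st\bullet)$ is acyclic for $n\ge2$.
\end{lem}

\begin{proof}
 The unit $1+(a-1)t$ connects $a\in F^*$ with~$1$.
 In characteristic~$l$, the second assertion is immediate from (A)--(C).
 Otherwise, consider the multiplication by~$\zeta$ as a map
$\Z/l(n-1)\rarrow\Z/l(n)$.
 By (A) and~(B), the only cohomology of its cone over $F\st p$ is
$A_n(F\st p)$.
 Now apply~(C) to the weights $n-1$ and~$n$.
\end{proof}

 By the Eilenberg--Zilber theorem, a tensor product of $i$ simplicial
spaces $A_n(F\st\bullet)$ with $n\ge1$ has no homology in degrees
below~$i$.

\begin{cor}
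 For admissible $F$ and $n\ge3$, the difference of the evaluations at
$1$ and~$0$ is a surjective map
$H_{3,n}(A(F\st1))\rarrow H_{3,n}(A(F))$.
\end{cor}

\begin{proof}
 Consider the weight~$n$ part of the bicomplex $\Br(A(F\st\bullet))$.
 Its row of bar degree~$1$ is acyclic.
 The row of bar degree $i\ge2$ has no homology in total degrees
below~$2i$.
 So the total homology vanishes in degree~$3$.
 On the other hand, the algebras $A(F\st p)$ are quadratic, so
the columns have no homology in bar degrees~$\le2$.
 Hence the third total homology is the cokernel of our map.
\end{proof}

\subsection{Five-term relations}  \label{five-term}
 Let $O^\flat$ be the set of all $x\in O$ with $x$, $1-x\in O^*$.
 Put $\st x=x\ot(1-x)$.
 The pre-Bloch group $\PB(O)$ has generators $[x]$, \ $x\in O^\flat$,
and relations
\begin{equation}  \label{five}
 [x]-[y]+\Bigl[\frac yx\Bigr]-\Bigl[\frac{1-x^{-1}}{1-y^{-1}}\Bigr]
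 +\Bigl[\frac{1-x}{1-y}\Bigr]=0, \qquad x-y\in O^*.
\end{equation}
 Let $(O^*\ot O^*)_\sigma$ be the quotient of $O^*\ot_\Z O^*$ by
the tensors $a\ot b+b\ot a$.
 The rule $[x]\mapsto\st x$ defines a map
$\lambda\colon\PB(O)\rarrow(O^*\ot O^*)_\sigma$, whose kernel is
the Bloch group $\Bl(O)$.
 We need one more known result.
\begin{enumerate}
\item[(D)] For a semilocal ring $O$ with infinite residue fields,
the cokernel of $\lambda$ is $\mathrm K_2(O)$, and there is a natural
surjection from the cokernel of $\KM_3(O)\rarrow\mathrm K_3(O)$ onto
$\Bl(O)$.
 This is due to Suslin~\cite{S1} for fields and to Mirzaii and
Mokari~\cite{MM} in general.
\end{enumerate}
 Denote by $S(O)\subset R(O)$ the span of the tensors $a\ot b+b\ot a$.

\begin{prop}
 For an admissible field $F$, the map
$\lambda\colon\PB(F)/l\rarrow R(F)/S(F)$ is an isomorphism.
\end{prop}

\begin{proof}
 By~(A), there is an exact sequence of simplicial vector spaces
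$$
 0\rarrow E\rarrow\PB/l\rarrow R/S\rarrow0,
$$
all functors being evaluated on $F\st\bullet$.
 Lemma~\ref{contraction} gives $H_1(V\ot V)=0=H_2(A_2)$, so $H_1(R)=0$.
 As $S$ is a quotient of $V\ot V$, we have $H_0(S)=0$.
 Thus $H_1(R/S)=0$.
 In $H_0(\PB)$ any two generators $[x]$ and $[y]$ are identified by
$[(1-t)x+ty]$, and then \eqref{five} shows that they vanish.
 Hence $H_0(E)=0$.
 It remains to check that the two evaluation maps $E(O)\rarrow E(F)$
agree, where $O=F\st1$.

 Quillen's localization and homotopy invariance theorems give exact
sequences
$$
 0\rarrow\mathrm K_i(F)\rarrow\mathrm K_i(O)\rarrow
 \bigoplus\nolimits_{P\ne t,\,t-1}\mathrm K_{i-1}(F[t]/P)\rarrow0,
$$
with $P$ monic and irreducible.
 Since $F$ is infinite, $(F[t]/P)^*$ is generated by polynomials of
degree $<\deg P$ that vanish neither at $0$ nor at~$1$.
 Using the symbols $\{P,f,g\}$ with such $f$, $g$ and induction on
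the degree, we see that $\KM_3(O)$ surjects onto the direct sum for
$i=3$.
 By~(D), the map $\Bl(F)\rarrow\Bl(O)$ is then surjective.
 The sequence for $i=2$ shows that any element of $\mathrm K_2(O)$
killed by~$l$ is the sum of such an element of $\mathrm K_2(F)$ and
a symbol $\{\zeta,f\}$, \ $f\in O^*$.

 Let $z\in\PB(O)$ represent an element of $E(O)$, so that
$\lambda(z)=ly$ for some~$y$.
 The image of $y$ in $\mathrm K_2(O)$ is killed by~$l$.
 Therefore $y=y_0+\zeta\ot f+\lambda(z')$, where $y_0$ is defined over
$F$ and $ly_0=\lambda(z_0)$ with $z_0\in\PB(F)$.
 Now $z-lz'-z_0$ belongs to $\Bl(O)$, so it comes from~$F$.
 Thus $z$ is constant modulo~$l$.
\end{proof}

\Section{The Degree Filtration}  \label{filtration-secn}

\subsection{Inverting one polynomial}  \label{step}
 Let $F$ be an admissible field.
 Well-order the monic irreducible polynomials in $F[t]$ so that
the degree is nondecreasing.
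 For such a polynomial $P$, of degree~$d$, put
$$
 O=O_P=F[t][\,Q^{-1}:Q<P\,],\qquad O'=O[P^{-1}],\qquad L=F[t]/P.
$$
 All nonzero polynomials of degree $<d$ are units of~$O$.
 The field $L$ is admissible.
 For $\xi\in L$, let $\tilde\xi$ be its representative of degree $<d$.
 We write $A$, $V$, $R$, $S$ for the objects related to $O$, and use
primes for $O'$ and bars for~$L$.
 So $V'=V\oplus kP$.
 The map $A\rarrow\bar A$ is surjective.
 Put $W=\Ker(V\to\bar V)$.

 By Milnor's split exact sequence~\cite[Theorem~2.3]{Mil}, an element
of $A(F(t))$ with zero residues at all $Q$ lies in $A(F)$.
 A residue at $Q$ can be cancelled by an element of $\{Q\}A(O_Q)$,
whose other residues lie at smaller polynomials.
 It follows that $A$ consists of all elements with zero residues at
all $Q\ge P$.
 Therefore the residue at~$P$, given by $\{P\}a\mapsto\bar a$,
identifies the right $A$-module $A'/A$ with $\bar A$, as required
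in Lemma~\ref{gysin}.

 The algebras $A(O_P)$ form a continuous well-ordered chain which
begins with $A(F)$ and has the union $A(F(t))$.
 Transfinite induction will always refer to this chain.

\subsection{Linear tensors}  \label{linear}
 An \emph{arrangement ring} is a ring
$X=k_0[y_1,\dotsc,y_r][\ell_1^{-1},\dotsc,\ell_q^{-1}]$, where $k_0$
is a prime field and the $\ell_j$ are nonzero polynomials of
degree~$\le1$.
 An integrable tensor over a field is \emph{linear} if it is a sum of
images of elements of spaces $C_n(X)$ under homomorphisms from
arrangement rings to that field.
 All integrable tensors of weight $\le2$ over a field are linear, since
the relations are spanned by the tensors~$\st x$.

\begin{lem} \
\begin{enumerate}
\item Any linear tensor in $C_n(L)$ lifts to $C_n(O)$.
\item For $c\in F$, the specialization $C_n(F(t))\rarrow C_n(F)$
defined by the uniformizer $t-c$ takes linear tensors to linear ones.
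\end{enumerate}
\end{lem}

\begin{proof}
 Part~(1): given $X\rarrow L$, lift the images of the $y_i$ to
polynomials of degree $<d$.
 Each $\ell_j$ becomes a nonzero polynomial of degree $<d$.
 So the homomorphism lifts to $X\rarrow O$.

 Part~(2): we may take $c=0$.
 Let $\phi\colon X\rarrow F(t)$ send $y_i$ to $f_i/f_0$, where
$f=(f_0,\dotsc,f_r)$ are polynomials of degree~$\le e$.
 Homogenize the $\ell_j$ to linear forms in $f$, and add the form
$\ell_0=f_0$.
 Let $o_j$ be the order of $\ell_j(f)$ at $t=0$.
 The tuples $g$ of polynomials of degree $\le e$ such that $t^{o_j}$
divides $\ell_j(g)$ for all~$j$ are the points of a linear space $\Xi$
over~$k_0$.
 The coefficient of $t^{o_j}$ in $\ell_j(g)$ is a linear form on $\Xi$
which is nonzero at $f\in\Xi(F)$.
 Inverting these forms gives an arrangement ring $X'$ and
a homomorphism $X'\rarrow F$.

 The generic point of $\Xi$ defines a map $X\rarrow(\Frac X')(t)$.
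 Since $X^*$ is generated by $k_0^*$ and the $\ell_j$, this map
followed by specialization at $t=0$ takes $V(X)$ into $V(X')$.
 By~\eqref{intersection}, it takes $C_n(X)$ into $C_n(X')$.
 The composition $C_n(X)\rarrow C_n(X')\rarrow C_n(F)$ is
the specialization of~$\phi$.
\end{proof}

\subsection{The kernel in weight one}  \label{weight-one}
 A \emph{special unit} is an element $x=1-P/a$, where $a$ is a monic
polynomial of degree~$d$ invertible in~$O$.
 Both $x$ and $(1-x)/P$ are units of~$O$.
 If $x\ne y$ are special units, then $(x-y)/P\in O^*$, because two
monic polynomials of degree $d$ differ by a polynomial of smaller
degree.

\begin{lem}
 The special units generate the kernel of $O^*\rarrow L^*$.
 In particular, they span~$W$.
\end{lem}

\begin{proof}
 Let $G$ be the quotient of $O^*$ by the special units, and
$\gamma(\xi)\in G$ the class of~$\tilde\xi$.
 In $G$, a polynomial of degree $d$ invertible in $O$ equals its
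remainder modulo~$P$.
 So the elements $\gamma(\xi)$ generate $G$, and
$\gamma(\xi\eta)=\gamma(\xi)\gamma(\eta)$ whenever
$\deg\tilde\xi+\deg\tilde\eta\le d$.
 It suffices to prove this equation for all $\xi$, $\eta\in L^*$.

 We use induction on $e=\deg\tilde\xi$, the case $e=0$ being clear.
 By a dimension count, there is $v\in L^*$ with $\deg\tilde v\le e-1$
such that $v\eta$ has a representative of degree $\le d-e$.
 Then
$$
 \gamma(v)\gamma(\xi\eta)=\gamma(\xi v\eta)=\gamma(\xi)\gamma(v\eta)
 =\gamma(\xi)\gamma(v)\gamma(\eta). \qedhere
$$
\end{proof}

\subsection{The kernel in weight two}  \label{weight-two}
 The \emph{height} of a rational function is the larger of the degrees
of its numerator and denominator in lowest terms.
 Taking the residue at $P$ shows that
\begin{equation}  \label{residue-test}
 r+u\ot P+P\ot v\in R',\quad r\in V\ot V,\quad u,v\in V
 \quad\Longrightarrow\quad u-v\in W.
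\end{equation}

\begin{lem}
 The space $R$ is spanned by the tensors $a\ot(-a)$ with $a\in O^*$
and the tensors $\st x$ with $x\in O^\flat$ of height~$\le d$.
\end{lem}

\begin{proof}
 Special units have height $\le d$.
 By transfinite induction, it is enough to show that $R'$ is spanned
by $R$, the tensors $a\ot(-a)$ with $a\in O'^*$, and $\st x$ with
$x$~special.
 The span of the tensors $a\ot(-a)$ contains $S'$, since
\begin{equation}  \label{polar}
 ab\ot(-ab)=a\ot(-a)+b\ot(-b)+(a\ot b+b\ot a).
\end{equation}
 Modulo $S'$ and $P\ot(-P)$, any element of $R'$ has the form
$r+u\ot P$ with $r\in V\ot V$ and $u\in V$.
 By~\eqref{residue-test}, $u\in W$.
 Finally, $\st x\equiv x\ot P$ modulo $V\ot V$ for special~$x$.
\end{proof}

\begin{prop}
 The kernel of $R\rarrow\bar R$ is spanned by the following tensors:
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item $v\ot w+w\ot v$, where $v\in V$ and $w\in W$;
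\item $(-x)\ot x$, where $x$ is a special unit;
\item $\delta(x,y)=x\ot\frac{1-x}{1-y}-(1-y)\ot\frac xy$, where
$x$, $y\in O^\flat$ and $(x-y)/P\in O^*$.
\end{enumerate}
\end{prop}

\begin{proof}
 We have
$$
 \delta(x,y)=\st x-\st y-
 \bigl(\tfrac xy\ot(1-y)+(1-y)\ot\tfrac xy\bigr).
$$
 So the span $I$ of the listed tensors lies in the kernel.
 The tensors~(a) span the kernel of $S\rarrow\bar S$.
 It therefore suffices to show that $R/(I+S)\rarrow\bar R/\bar S$ is
injective.
 By Proposition~\ref{five-term} for $L$, this will follow once we know
that $[\xi]\mapsto\st{\tilde\xi}$ defines a surjection
$\PB(L)\rarrow R/(I+S)$.

 Let $x=f/g\in O^\flat$ be in lowest terms, with height $\le d$ and
image $\xi\in L$.
 Then $f-g\tilde\xi=Pq$ with $\deg q<d$.
 So either $x=\tilde\xi$, or the pair $(x,\tilde\xi)$ is as in~(c).
 In both cases
\begin{equation}  \label{independence}
 \st x\equiv\st{\tilde\xi}\pmod{I+S}.
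\end{equation}

 Now let $\xi_1\ne\xi_2$ belong to $L^\flat$.
 By a dimension count, $\xi_i$ lifts to a fraction $f_i/g_i$ with
$\deg f_i\le\lfloor d/2\rfloor$ and
$\deg g_i\le\lfloor(d-1)/2\rfloor$.
 The polynomials $f_i$, \ $g_i$, \ $f_i-g_i$, and $f_1g_2-f_2g_1$ are
nonzero of degree $<d$.
 So the relation~\eqref{five} for $x=f_1/g_1$ and $y=f_2/g_2$ is
defined over $O$ and holds in $R/S$.
 Its other three arguments are
$$
 \frac{f_2g_1}{f_1g_2},\qquad
 \frac{(f_1-g_1)f_2}{(f_2-g_2)f_1},\qquad
 \frac{(g_1-f_1)g_2}{(g_2-f_2)g_1}.
$$
 All five have height~$\le d$.
 By~\eqref{independence}, our map is well defined.

 To prove surjectivity, by the Lemma and~\eqref{independence} it
remains to consider $a\ot(-a)$.
 By~\eqref{polar}, its class in $R/(I+S)$ is additive in~$a$, and
by~(b) it vanishes on special units.
 Lemma~\ref{weight-one} allows us to assume that $a\ne1$ is
a polynomial of degree $<d$.
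 Then $a\ot(-a)=\st a+\st{a^{-1}}$, which is in the image.
\end{proof}

\Section{Tensors of Weight Three}  \label{weight-three-secn}

\subsection{Elementary tensors}  \label{elementary}
 Define the shuffle product by
$v*(a\ot b)=v\ot a\ot b+a\ot v\ot b+a\ot b\ot v$.
 Over any field $E$, the following tensors will be called
\emph{elementary}:
\begin{gather}
 a\ot(-a)\ot a,\qquad v*r, \label{first-kind} \\
 x\ot(1-x)\ot(x-1),\qquad (x-1)\ot(1-x)\ot x,\qquad
 (-x)\ot x\ot(1-x), \label{second-kind}
\end{gather}
and
\begin{align*}
 \alpha(x,y)&=x\ot\tfrac{1-x}{1-y}\ot\tfrac{x-y}{1-y}
 -(1-y)\ot\tfrac xy\ot\tfrac{y-x}y+x\ot(1-y)\ot\tfrac y{y-1}, \\
 \beta(x,y)&=x\ot y\ot(1-y)+y\ot x\ot(1-x)+x\ot(1-p)\ot z-y\ot p\ot z.
\end{align*}
 Here $a$, $v\in E^*$, \ $r\in R(E)$, the elements $x\ne y$ lie in
$E^\flat$, and
$$
 p=\frac{1-y}{x-y},\qquad z=\frac{1-y}{1-x}=\frac p{p-1}.
$$

\begin{lem}
 Elementary tensors are integrable and linear.
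\end{lem}

\begin{proof}
 The identities $\{a,1-a\}=\{a,-a\}=0$ and skew-commutativity give
integrability of \eqref{first-kind} and~\eqref{second-kind}.
 They also show that the last two factors have zero product in each
term of $\alpha$ and~$\beta$.
 Multiplying the first two factors in $\alpha$ gives
$$
 \{x,1-y\}\ot\Bigl(\frac{1-y}{x-y}\cdot\frac{y-x}y\cdot
 \frac y{y-1}\Bigr)=\{x,1-y\}\ot1=0.
$$
 For $\beta$ it gives
$$
 (\{x,y\}+\{x,1-p\}+\{p,y\})\ot z=\{px,(1-p)y\}\ot z,
$$
which vanishes because $px+(1-p)y=1$.

 To see linearity, we may assume $r=\st x$.
 Regard $a$, $v$, $x$, $y$ as independent variables over the prime
field.
 Up to sign, all entries of our tensors are Laurent monomials in
$a$, $v$, $x$, $y$, $1-x$, $1-y$, and $x-y$.
 So the tensors come from an arrangement ring.
\end{proof}

\subsection{Removing one polynomial}  \label{removing}
 We return to the notation of~\ref{step}.

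\begin{prop}
 Any $c\in C_3(O')$ is the sum of an element of $C_3(O)$ and a linear
combination of elementary tensors over $F(t)$.
\end{prop}

\begin{proof}
 Expand $c$ according to $V'=V\oplus kP$.
 We subtract elementary tensors lying in $V'^{\ot3}$ until $P$ no longer
occurs; this suffices by~\eqref{intersection}.
 Notice that applying a linear function to the first or the last factor
of $c$ produces an element of~$R'$.

 Subtracting a multiple of $P\ot(-P)\ot P$ removes the term with three
factors~$P$.
 Let the terms with two such factors be
$$
 u_1\ot P\ot P+P\ot u_2\ot P+P\ot P\ot u_3,\qquad u_i\in V.
$$
 Taking the coefficient of $P$ in the last factor and in the first one,
we find from~\eqref{residue-test} that $u_1-u_2$ and $u_2-u_3$ lie
in~$W$.
 After subtracting $u_2*(P\ot(-P))$, we have $u_2=0$ and
$u_1$, $u_3\in W$.
 By Lemma~\ref{weight-one}, the remaining two terms are removed by
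the first two tensors in~\eqref{second-kind} with $x$~special.

 Now $P$ occurs at most once in each term.
 Let $c_i\in V\ot V$ be the coefficient of $P$ in the $i$-th position.
 Then $c_1\in R$, and subtracting $P*c_1$ makes $c_1=0$.
 Apply to the last factor of $c$ the linear functions vanishing on~$P$.
 By~\eqref{residue-test}, we get $c_2\in W\ot V$.
 For $x$ special and $v\in V$, the tensor $v*\st x$ contains $P$ at
most once in each term, with $c_1=0$ and $c_2=x\ot v$.
 So we can also make $c_2=0$.

 At this point $c\equiv c_3\ot P$ modulo $V^{\ot3}$, and $c_3\in R$.
 Applying linear functions to the first factor shows that
$c_3\in V\ot W$.
 In particular, $c_3$ is a combination of the tensors (a)--(c) of
Proposition~\ref{weight-two}.
 The tensors (b) and~(c) lie in $V\ot W$.
 For them we have, modulo $V^{\ot3}$,
$$
 (-x)\ot x\ot(1-x)\equiv(-x)\ot x\ot P,\qquad
 \alpha(x,y)\equiv\delta(x,y)\ot P.
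$$
 So we may assume that $c_3=h+h^{\mathrm t}$, where $h\in V\ot W$
and $h^{\mathrm t}$ is the transposed tensor, while still
$c_3\in V\ot W$.
 Then $h^{\mathrm t}\in(W\ot V)\cap(V\ot W)=W\ot W$.
 Thus $c_3$ is a combination of tensors $x\ot y+y\ot x$ with
$x$ and $y$ special.
 For $x=y$ this tensor is twice the tensor~(b).
 For $x\ne y$ the elements $p$, \ $1-p$, and $z$ are units of $O$, so
$$
 \beta(x,y)\equiv(x\ot y+y\ot x)\ot P \pmod{V^{\ot3}}. \qedhere
$$
\end{proof}

\subsection{Linearity in weight three}  \label{linearity}
\begin{thm}
 Over an admissible field $F$, every integrable tensor of weight~$3$ is
linear.
\end{thm}

\begin{proof}
 By Corollary~\ref{contraction} with $n=3$, any $c\in C_3(F)$ is
the difference of the specializations at $1$ and $0$ of a tensor
$c(t)\in C_3(F(t))$.
 By Proposition~\ref{removing}, Lemma~\ref{elementary}, and transfinite
induction, $c(t)$ is the sum of an element of $C_3(F)$ and a linear
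tensor.
 The first summand cancels in the difference.
 The second one has linear specializations by Lemma~\ref{linear}(2).
\end{proof}

\Section{Silly Filtrations and Change of Coefficients}
\label{silly-secn}

\subsection{Weight truncations}  \label{truncations}
 In this section $M/K$ is any Galois extension and $k=\Z$ or~$\Z/m$.
 We use the following standard properties of the category~$\D$
(cf.~\cite[9.2--9.5]{P1}).
 It is generated by a DG-category with the objects $k[L](i)$, which
is obtained from the one with integral coefficients by applying
${-}\lot_\Z k$.
 The twists are autoequivalences, and
$$
 \Hom_\D(k[L](i),k[L'](j)[c])=H^c(L\ot_KL',\,k(j-i)).
$$
 This group vanishes for $j<i$, and for $j=i$, \ $c\ne0$.
 For $k=\Z/m$ it also vanishes when $c<0$.
 In that case $\M$ is an exact category, $\theta^0$ and $\theta^1$ are
bijective, and $\theta^2$ is injective~\cite[A.8]{P1}.

 Let $\T\supset\D$ be the derived category of DG-modules over our
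DG-category.
 Finite direct sums of objects $k[L](i)$ with a fixed~$i$ are called
\emph{pure of weight~$i$}.
 They are compact in~$\T$.
 So any $Y\in\T$ has functorial truncation triangles
$Y_{\ge i}\rarrow Y\rarrow Y_{<i}$.
 Here $Y_{\ge i}$ lies in the localizing subcategory generated by
the pure objects of weights $\ge i$, and $Y_{<i}$ is right orthogonal
to it.
 The truncations preserve $\M$ \cite[3.1]{P1}.

 The object $\gr^iY=(Y_{\ge i})_{<i+1}$ belongs to the localizing
subcategory generated by the pure objects of weight~$i$.
 This is the derived category of modules over the big ring of
morphisms between the objects $k[L]$.
 So we can speak of the cohomology of $\gr^iY$; it consists of
the groups $\Hom(k[L](i),\gr^iY[c])$.

\begin{lem}
 Suppose that $Y_{\ge b+1}=0$ and that $\gr^iY$ has cohomology in
degrees $\le e_i$ for $a\le i\le b$.
 Then any morphism $X\rarrow Y[c]$ with $X\in\M_{\ge a}$ factors
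through an iterated extension of objects $Q[c-e]$, with $Q$ pure of
a weight $a\le i\le b$ and $e\le e_i$.
\end{lem}

\begin{proof}
 The morphism factors through $Y_{\ge a}[c]$, which is a finite
extension of the objects $\gr^iY[c]$.
 Represent $\gr^iY$ by a complex of free modules in degrees $\le e_i$.
 It is a directed union of finite complexes of finitely generated
free modules, so any morphism into it from a compact object factors
through one of them.

 It remains to see that this factorization property passes to
extensions $Y'\rarrow Y\rarrow Y''$.
 Let $X\rarrow Y$ be a morphism with $X$ compact, and factor
$X\rarrow Y''$ through an object $Z''$ of the required form.
 The morphism $Z''\rarrow Y'[1]$ extends to the compact cone of
$X\rarrow Z''$, and this extension factors through some $Z'[1]$.
 We obtain an extension $Z$ of $Z''$ by $Z'$ and morphisms
$X\rarrow Z\rarrow Y$.
 Their composition differs from the original morphism by one that
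factors through $Y'$, and hence through another object of the required
form.
\end{proof}

\subsection{A criterion}  \label{criterion}
 For each $L$ there is a unique distinguished triangle
$$
 J^\circ\rarrow k[L]\rarrow J\rarrow J^\circ[1]
$$
with $J^\circ$ in the localizing subcategory generated by the pure
objects of negative weights and $J$ right orthogonal to it.
 Pure objects of weights $\ge0$ have no morphisms into the shifts
of~$J^\circ$.
 Therefore $J_{\ge0}=k[L]$ and
\begin{equation}  \label{injective}
 \Hom(X,J[c])=0\qquad\text{for $X\in\M$ and $c\ne0$.}
\end{equation}
 Put $B_n=\gr^{-n}J=\gr^{-n}J^\circ[1]$ for $n\ge1$.
 For $1\le s\le\infty$, consider the condition
\begin{equation} \tag{$\mathrm B_s$}
 H^c(B_n)=0\qquad\text{for all $L$, \ $n\ge1$, and
 $c>\max(0,\,n-s-1)$.}
\end{equation}

\begin{prop}
 Let $k=\Z/m$.
\begin{enumerate}
\item Assume $(\mathrm B_s)$, and let $X\in\M_{\ge a}$, \
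$Y\in\M_{\le b}$.
 Then $\theta^c$ is surjective for $c\ge b-a-s+1$ and bijective for
$c\ge b-a-s+2$.
\item The silly filtration conjecture is equivalent to
$(\mathrm B_\infty)$.
\end{enumerate}
\end{prop}

\begin{proof}
 Call $Z\in\D$ \emph{$a$-effaceable} if any morphism $X\rarrow Z$
with $X\in\M_{\ge a}$ is annihilated by an admissible epimorphism
$X'\rarrow X$ with $X'\in\M_{\ge a}$.
 Such objects are closed under extensions and include $Q[1]$ for all
pure~$Q$.
 We will also use the following remark.
 For $X\in\M_{\ge a}$, any class $\eta\in\Ext^1_\M(X,X'')$ comes from
$\Ext^1_\M(X,X''_{\ge a+1})$, because $\Hom(X,Q[1])=0$ for pure $Q$ of
weight~$\le a$.

 Part~(1): we claim that $Q[c]$ is $a$-effaceable when $Q$ is pure of
weight~$b$ and $c\ge\max(1,\,b-a-s+1)$.
 This is trivial for $b<a$, and we use induction on $b-a$.
 After twisting, we may assume that $b=0$, \ $Q=k[L]$, and $c\ge2$.
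 By~\eqref{injective}, a morphism $X\rarrow Q[c]$ factors through
$J^\circ[c]$.
 By Lemma~\ref{truncations}, it then factors through an extension of
objects $Q'[c-e]$, with $Q'$ pure of a weight $a\le-n\le-1$ and
$e\le\max(1,n-s)$.
 If $e\le1$, then $c-e\ge\max(1,\,-a-s)$.
 If $e\le n-s$, then $c-e\ge-n-a+1\ge1$.
 In both cases $c-e\ge\max(1,\,-n-a-s+1)$, so the induction assumption
applies to $Q'[c-e]$.
 This proves the claim.

 Let $f\colon X\rarrow Y[c]$, where $c\ge2$ and $c\ge b-a-s+1$.
 By the claim, $f=f''\eta$ with $\eta\in\Ext^1_\M(X,X'')$ and
$f''\in\Hom(X'',Y[c-1])$.
 By the remark, we can take $X''\in\M_{\ge a+1}$.
 Induction on~$c$ now shows that $f$ is in the image of~$\theta^c$.

 Let $\theta^c(\xi)=0$, where $c\ge2$ and $c\ge b-a-s+2$.
 Write $\xi=\xi''\eta$, where $\eta$ is the class of an exact triple
$X''\rarrow X'\rarrow X$ with $X''\in\M_{\ge a+1}$.
 Then $\theta^{c-1}(\xi'')$ extends to~$X'$.
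 By surjectivity, the extension has the form $\theta^{c-1}(\xi')$.
 By induction on~$c$, the restriction of $\xi'$ to $X''$ is~$\xi''$.
 Hence $\xi=0$.

 Part~(2): one implication is part~(1) with $s=\infty$.
 Assume the conjecture.
 Then $Q[c]$ is $a$-effaceable for all pure $Q$, all $c\ge1$, and
all~$a$.
 We show that $H^c(B_n)=0$ for $c\ge1$ by induction on~$n$.
 Put $a=-n$ and $J'=J_{\ge a+1}$, and let $X$ be pure of weight~$a$.
 Since $\Hom(X,J[*])=0$, we have
$$
 \Hom(X,B_n[c])\simeq\Hom(X,J'[c+1]).
$$
 By the induction assumption and Lemma~\ref{truncations}, any element
$f$ of this group factors through an $a$-effaceable object.
 So $f=f''\eta$ as above, with $X''\in\M_{\ge a+1}$ and
$f''\in\Hom(X'',J'[c])=\Hom(X'',J[c])$.
 The last group is zero by~\eqref{injective}.
\end{proof}

\subsection{Change of coefficients}  \label{coefficients}
\begin{lem}
 The condition $(\mathrm B_s)$ holds for $\Z/m$ if and only if it
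holds for $\Z/l$ for all primes $l\mid m$.
\end{lem}

\begin{proof}
 The functor ${-}\lot_\Z k$ preserves the localizing subcategories
generated by pure objects and their right orthogonals.
 So it commutes with the truncations and with the construction of~$J$.
 Thus $\RHom(k[L'](-n),B_n)\simeq E\lot_\Z k$, where the complex of
abelian groups $E$ does not depend on~$k$.
 By the universal coefficient formula, $H^c(E\lot_\Z\Z/m)=0$ for all
$c>e$ if and only if $H^c(E)$ is $m$-divisible for $c>e$ and has no
$m$-torsion for $c>e+1$.
 This holds for $m$ if and only if it holds for all its prime divisors.
\end{proof}

\subsection{The Tate case}  \label{tate}
\begin{lem}
 Let $M=K$ and $k=\Z/l$, where $K$ contains a primitive $l$-th root of
unity or has characteristic~$l$.
 If $A=\KM(K)/l$ is $s$-diagonal, then $(\mathrm B_s)$ holds.
\end{lem}

\begin{proof}
 Here $\T$ is the derived category of weight-graded DG-modules over
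the DG-algebra $U=\bigoplus_n\RHom(k,k(n))$.
 The object $J$ is the trivial module~$k$, and $B_n$ is the weight~$n$
component of $k\lot_Uk$.
 Let $l\ne\chr K$.
 By the norm residue theorem $H^*(U)=A[\tau]$, where $A_n$ has weight
and degree~$n$, while $\tau$ has weight~$1$ and degree~$0$.
 The filtration of the bar-complex of $U$ by length gives a spectral
sequence
$$
 H(A)\ot(k\oplus k\tau')\Longrightarrow H^*(k\lot_Uk),
$$
where $H_{i,n}(A)$ has cohomological degree $n-i$, and $\tau'$ has
weight~$1$ and degree~$-1$.
 So only $H_{n-c,\,n}(A)$ and $H_{n-c-2,\,n-1}(A)$ contribute to
$H^c(B_n)$.
 Both vanish for $c>\max(0,\,n-s-1)$.
 For $l=\chr K$ one has $H^*(U)=A$ by~\cite{GL1}, and only the first
of these spaces contributes.
\end{proof}

\Section{Conclusions and Epilogue}  \label{conclusions-secn}

\subsection{Proof of Theorem~1}
 The Milnor ring of a finite field vanishes in weights $\ge2$, so it is
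Koszul modulo~$l$.
 We treat all admissible fields $F$ simultaneously, by induction on
$n\ge4$.

 Use the notation of~\ref{step}, and put $N=\bar A\lot_Ak$.
 By Theorem~\ref{linearity} for $L$ and Lemma~\ref{linear}(1), the maps
$C_j(A)\rarrow C_j(\bar A)$ are surjective for $j\le3$.
 The algebra $\bar A$ is quadratic.
 Lemmas~\ref{large} and~\ref{gysin} with $s=1$ show that $A'$ is
quadratic whenever $A$ is.
 By transfinite induction, all the algebras $A(O_P)$ are quadratic.

 By the induction assumption for the field $L$, the algebra $\bar A$ is
$3$-diagonal in weights $<n$.
 So Lemma~\ref{large} applies with $s=2$ and $w=n-1$, and $N$ is
$2$-diagonal in weights $<n$.
 By Lemma~\ref{gysin}, the map $H_{3,n}(A)\rarrow H_{3,n}(A')$ is
surjective.
 By transfinite induction, so is the map
$$
 H_{3,n}(A(F))\rarrow H_{3,n}(A(F(t))).
$$
 The specializations at $0$ and $1$ are both left inverse to this map,
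so they coincide.
 The two evaluation maps on $H_{3,n}(A(F\st1))$ factor through them,
and hence coincide as well.
 By Corollary~\ref{contraction}, $H_{3,n}(A(F))=0$. \qed

\subsection{Proof of Theorem~2}
 The first assertion of part~(1) follows from
Proposition~\ref{criterion}(2) and Lemma~\ref{coefficients}.
 The second one then follows from Positselski's
criterion~\cite[9.1 and~9.5]{P1}, applied to the coefficients $\Z/l$.

 In part~(2), suppose first that $M=K$.
 By Theorem~1 and Lemma~\ref{tate}, the condition $(\mathrm B_3)$ holds
for all the rings $\Z/l$ with $l\mid m$.
 By Lemma~\ref{coefficients}, it holds for $\Z/m$.
 Proposition~\ref{criterion}(1) gives the stated ranges.
 When $b-a\le4$, the map $\theta^c$ is thus bijective for $c\ge3$ and
surjective for $c=2$.
 As $\theta^0$, $\theta^1$ are always bijective and $\theta^2$ is
injective, all the maps are bijective.

 In general, let $\rho^*$ be the extension of scalars from $K$ to $M$
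and $\rho_*$ its right adjoint.
 They restrict to adjoint exact functors between the categories $\M$
for $M/K$ and for $M/M$, and they preserve the weights.
 So the map $\theta^c$ for the pair $(X,\rho_*\rho^*Y)$ is identified
with the one for $(\rho^*X,\rho^*Y)$.
 Since $[M:K]$ is invertible in~$k$, the object $Y$ is a retract of
$\rho_*\rho^*Y=Y\ot k[M]$.
 Hence the map $\theta^c$ for $(X,Y)$ is a retract of a map already
considered. \qed

\subsection{Five consecutive weights}
 Let $m$ be prime to $\chr K$.
 Denote by $\F_{[a,b]}$ the exact category of finitely filtered discrete
$G_K$-modules over $\Z/m$ of the following kind.
 The $i$-th graded piece is a finite direct sum of modules
$\mu_m^{\ot i}[G_K/G_L]$ with $K\subset L\subset M$, and it vanishes
for $i\notin[a,b]$.
 A triple is exact if it is split exact on the graded pieces.

\begin{cor}
 Under the hypotheses of Theorem~\textup{2(2)}, the triangulated
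category generated by the motives $\Z/m[L](i)$ with $a\le i\le a+4$ is
equivalent to $\D^b(\F_{[a,a+4]})$.
 This applies to any field $K$ of characteristic different from~$l$,
with $m=l^r$ and $M=K(\mu_l)$.
\end{cor}

\begin{proof}
 By~\cite[9.3]{P1}, the equivalence $\F\simeq\M$ extends to
a triangulated functor $\D^b(\F)\rarrow\D$.
 The truncations are exact functors adjoint to the inclusions, so
the groups $\Ext$ in $\F_{[a,a+4]}$ and in $\F$ agree.
 By Theorem~2(2), the functor is fully faithful on
$\D^b(\F_{[a,a+4]})$.
\end{proof}

\subsection{The Steinberg ideal}  \label{steinberg-ideal}
 Let $k=\Z/l$ again, and let $K$ be as in Theorem~1.
 If $l=2$, assume that $-1$ is a square in~$K$.
 Then $A=\KM(K)/l$ is the quotient of the exterior algebra
$\Lambda=\Lambda(K^*/K^{*l})$ by the ideal $J_K$ generated by
the elements $x\wedge(1-x)$.
 Module Koszulity Conjecture~1 of~\cite{P2} says that $J_K$ has
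a linear resolution over~$\Lambda$.
 We obtain its first step.

\begin{cor}
 All relations of the $\Lambda$-module $J_K$ follow from relations of
weight~$3$.
 Equivalently, $\Tor^\Lambda_{2,n}(A,k)=0$ for $n\ge4$.
\end{cor}

\begin{proof}
 Put $T=\Tor^\Lambda(A,k)$.
 Then $T_0=k$, and $T_1$ is the weight~$2$ component of~$J_K$.
 We first argue as Assmus~\cite{As} does for local rings.
 The spectral sequence~\eqref{spectral} reads
$H(A)\ot T\Longrightarrow H(\Lambda)$, and $\Lambda$ is Koszul.
 So for $n\ge4$ the space $T_{2,n}$ is killed by differentials from
$H_1(A)\ot T_2$, \ $H_2(A)\ot T_1$, and $H_{3,n}(A)$.
 The first term consists of permanent cycles, and the last one is zero
by Theorem~1.
 The second one has weight~$4$, and its image lies in $T_1\cdot T_1$ by
multiplicativity.
 It remains to show that the classes of $x\wedge(1-x)$ and
$y\wedge(1-y)$ have zero product in~$T$.

 Let $x\ne y$.
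 Let $U$ be a vector space with a basis $e$, $e'$, $f$, $f'$, $g$,
mapping to $x$, \ $1-x$, \ $y$, \ $1-y$, \ $x-y$.
 The terms of~\eqref{five} lift to the decomposable elements
\begin{gather*}
 q_1=ee',\qquad q_2=f'f,\qquad q_3=(f-e)(g-e), \\
 q_4=(e'-f')(g-f'),\qquad q_5=(g-e-f')(e'-e+f-f')
\end{gather*}
of $\Lambda^2U$, and $\sum_iq_i=0$.
 Let $I\subset\Lambda(U)$ be the ideal they generate.
 By naturality, it suffices to prove that
$\Tor_{2,4}^{\Lambda(U)}(\Lambda(U)/I,k)=0$.

 Let $U_i\subset U$ be the plane of~$q_i$.
 Modulo the weight~$3$ syzygies $U_iq_i=0$, the weight~$4$ syzygies
among the $q_i$ form the kernel of the surjection
$$
 \bigoplus\nolimits_{i=1}^5\Lambda^2(U/U_i)\rarrow\Lambda^4U.
$$
 This kernel has dimension $15-5=10$.
 The multiples of the syzygy $\sum_iq_i=0$ form the diagonal image of
the $10$-dimensional space $\Lambda^2U$.
 The diagonal map is injective.
 Indeed, a bivector vanishing modulo $U_1$ and modulo $U_2$ is
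a combination of $ef$, $ef'$, $e'f$, and $e'f'$.
 Vanishing modulo $U_3$ excludes the last three, and vanishing modulo
$U_4$ excludes the first one.
 So all syzygies of weight~$4$ follow from those of smaller weights,
as required.

 For $x=y$, use the ideal $(ee')\subset\Lambda(e,e')$, which plainly
has only linear relations.
\end{proof}

\subsection{The graded group coalgebra}  \label{group-coalgebra}
 Let $K$ contain a primitive $l$-th root of unity, and let $G$ be
the maximal pro-$l$ quotient of~$G_K$.
 Let $\mathcal C$ be the coalgebra of continuous functions
$G\rarrow\Z/l$ with its coaugmentation filtration.
 This filtration is dual to the one by powers of the augmentation ideal
in the completed group algebra.
 Koszulity of $A=\KM(K)/l$ would imply that $\gr\mathcal C$ is
quadratic dual to~$A$ (see \cite{PV,MPQT}).

\begin{cor}
 The natural map $\gr_n\mathcal C\rarrow C_n(A)$ is an isomorphism for
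$n\le5$.
\end{cor}

\begin{proof}
 By the norm residue theorem, the cobar-construction of $\mathcal C$
has the cohomology algebra $H^*(G,\Z/l)=A$.
 Since $\mathcal C$ is conilpotent, the bar-construction of this
DG-algebra is quasi-isomorphic to~$\mathcal C$.
 It lies in nonnegative cohomological degrees, and its filtration by
length induces the coaugmentation filtration on $H^0=\mathcal C$.
 The second page of the related spectral sequence is $H(A)$, and
$\gr_n\mathcal C$ is the space of permanent cycles in $H_{n,n}(A)$.
 The differential $d_r$, \ $r\ge2$, on this space takes values in
a subquotient of $H_{n-r,\,n-r+1}(A)$.
 For $n\le5$ this vanishes by quadraticity and Theorem~1.
\end{proof}

\subsection{Epilogue}
 The lemmas of Section~\ref{homological-secn} and the results of
Section~\ref{silly-secn} hold for every~$s$.
 Two things prevent us from going on to homological degree~$4$.
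 Corollary~\ref{contraction} would need Theorem~1 for the semilocal
ring $F\st2$, while we have proved it only for fields.
 We would also need linearity of integrable tensors of weight~$4$.
 Our proof in weight~$3$ rests on the presentation of weight~$2$ by
five-term relations, and we do not know a presentation of weight~$3$
that could take its place.

\end{document}
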